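\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\mathrm i}
\newcommand{\sS}{\mathsf S}
\newcommand{\sR}{\mathsf R}
\newcommand{\Gj}{\Gamma^{\mathrm{jump}}}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Toda systems of higher rank on the sphere]{A Borsuk--Ulam argument and Toda systems of higher rank on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $SU(N)$ \emph{Toda system}
$$
-\Delta u_i=\sum_{j=1}^{N-1}a_{ij}\,\rho_j\left(\frac{h_je^{u_j}}{\int_\Sigma h_je^{u_j}\,dV_g}-1\right),\qquad i=1,\dots,N-1,
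$$
on a two-sphere $\Sigma$, with an arbitrary metric and arbitrary smooth positive functions $h_j$.

When $N$ is a prime power, we prove existence for all parameters $\rho_i\notin4\pi\N$ above an explicit threshold that depends only on $N$. For every $N$ we obtain existence when the parameters are equal, large and not in $4\pi\N$. Both results come from a criterion that applies to all simple Lie algebras. The proof combines a finite complex, whose homology is computed from the Bernstein--Gelfand--Gelfand resolution, with a Borsuk--Ulam theorem for a cyclic group of rotations. No symmetry of the data is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a closed orientable surface of unit area. This paper concerns the existence of solutions to the \emph{Toda system}
\begin{equation}\label{toda}
-\Delta u_i=\sum_{j=1}^{r}a_{ij}\,\rho_j\left(\frac{h_je^{u_j}}{\int_\Sigma h_je^{u_j}\,dV_g}-1\right),\qquad i=1,\dots,r .
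\end{equation}
Here $(a_{ij})$ is the Cartan matrix of a complex simple Lie algebra $\g$ of rank $r$, the $h_i$ are smooth positive functions and the $\rho_i$ are positive numbers. The main example is the $SU(N)$ system, for which $r=N-1$, $a_{ii}=2$, $a_{i,i\pm1}=-1$ and the other entries vanish. It governs holomorphic curves in projective space and self-dual non-abelian Chern--Simons vortices, see \cite{BW,Du}.

The system has a variational structure. For $SU(N)$, the inequality of Jost and Wang \cite{JW} makes the energy coercive when every $\rho_i$ is below $4\pi$. Once a parameter exceeds this value, the energy has no lower bound. Solutions can blow up only when some $\rho_i$ approaches a multiple of $4\pi$ (Theorem \ref{t:compact}). The parameter space is thus divided into the boxes
$$
\mathcal B_k=\prod_{i=1}^r\bigl(4\pi k_i,\,4\pi(k_i+1)\bigr),\qquad k\in\N^r=\{0,1,2,\dots\}^r .
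$$
The basic question is in which boxes \eqref{toda} can be solved for all $g$ and $h_i$.

For $r=1$ one has the mean field equation, and Djadli \cite{Dj} proved that it is solvable in every box. On the sphere this is invisible to the Leray--Schauder degree, which vanishes for $k\ge2$ by \cite{CL}.

For $SU(3)$, the boxes with one index equal to zero were treated in \cite{JLW,MN}, and the box $k=(1,1)$ in \cite{MR}. On surfaces of positive genus, Battaglia, Jevnikar, Malchiodi and Ruiz \cite{BJMR} solved the system in all boxes by placing the two components on disjoint non-contractible curves. See \cite{Ba} for the other algebras of rank two. The sphere has no such curves, so the interaction between the components cannot be avoided. Jevnikar, Kallel and Malchiodi \cite{JKM} analysed it in the boxes $k=(k_1,1)$ and obtained existence there. Their proof rests on the torsion homology of a subset of a topological join, and they expected the approach to extend to general parameters.

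Degree computations for $SU(3)$ were begun in \cite{MR2,LLWY} and recently completed by Lee, Li, Wei, Yang and Zhang \cite{LLWYZ}. On the sphere, the degree in $\mathcal B_k$ is the coefficient of $x_1^{k_1}x_2^{k_2}$ in $(1-x_1)(1-x_2)(1-x_1x_2)^2$. It therefore vanishes in all but ten boxes. In higher rank the ways in which several components can concentrate together multiply with the order of the Weyl group, and none of the above results applies when all parameters are large.

\medskip

Our main result covers infinitely many ranks, and all sufficiently large non-critical parameters.

\begin{thm}\label{t:main}
Let $N\ge3$ be a prime power. Let $\Sigma$ be a sphere with any metric, and let $h_1,\dots,h_{N-1}$ be smooth positive functions. If
$$
\rho_i\notin4\pi\N\qquad\text{and}\qquad\rho_i>4\pi\bigl(2i(N-i)-N\bigr)\qquad\text{for } i=1,\dots,N-1,
$$
then the $SU(N)$ Toda system \eqref{toda} has a solution.
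\end{thm}

This follows from a criterion valid for every $\g$. Let $N$ denote the Coxeter number of $\g$, which agrees with the notation for $SU(N)$. Write each root in the basis of simple roots, so that it becomes a vector in $\Z^r$. Let $\mathcal R'$ be the set of positive roots that are not simple. For $n\ge2$ define integers $c_n(k)$ by
\begin{equation}\label{cn}
\sum_{k\in\N^r}c_n(k)\,x^k=\prod_{i=1}^r\frac{1-x_i}{1-x_i^n}\ \prod_{\alpha\in\mathcal R'}(1-x^\alpha)^2,\qquad x^k=x_1^{k_1}\cdots x_r^{k_r}.
\end{equation}

\begin{thm}\label{t:crit}
Let $\Sigma$ be a sphere with any metric, let the $h_i$ be smooth and positive, and let $k\ne0$. Suppose that $c_n(k)\neq0$ for some prime power $n\ge N-1$. Then \eqref{toda} has a solution for almost every $\rho\in\mathcal B_k$. If $\g$ is of type $A_r$, $B_r$, $C_r$ or $G_2$, it has a solution for every $\rho\in\mathcal B_k$.
\end{thm}

Let $(b_1,\dots,b_r)$ be the sum of the positive roots. For $SU(N)$ one has $b_i=i(N-i)$.

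\begin{cor}\label{c:cases}
The conclusion of Theorem \ref{t:crit} holds for $k\ne0$ in each of the following cases.
\begin{itemize}
\item[(i)] $N$ is a prime power and $k_i\ge2b_i-N$ for all $i$.
\item[(ii)] $\g$ is arbitrary, and all the $k_i$ are divisible by a common prime power $n\ge2N-1$.
\end{itemize}
In particular, for every $N$ the $SU(N)$ system on the sphere is solvable when $\rho_1=\dots=\rho_{N-1}$ and the common value is not in $4\pi\N$ and exceeds a constant depending only on $N$.
\end{cor}

\begin{rem}
For $N=3$ the threshold in Theorem \ref{t:main} is $\rho_1,\rho_2>4\pi$, so the theorem contains the result of \cite{JKM} on the sphere. Its main content is the case $N\ge4$. For instance, the threshold for $SU(4)$ is $\rho_1,\rho_3>8\pi$, $\rho_2>16\pi$. Case (i) of the corollary also applies to $B_r$ and $C_r$ when $r$ is a power of $2$, and to $D_r$ when $r-1$ is a power of $2$.

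We do not obtain existence in every box for every $\g$. When $N$ is not a prime power, as for $SU(6)$, the boxes outside the criterion remain open. So do some boxes below the threshold when $N$ is a prime power. We do not know whether the arithmetic hypothesis is necessary.
\end{rem}

\medskip

The idea is to compare the energy with that of the round sphere with constant $h_i$, and to look first at functions invariant under a rotation of order $n$. Such a function can concentrate either at a pole or along an orbit of $n$ points. Different components can use different meridians, so they need to meet only at the poles. The proof has four ingredients.

$\bullet$ A projection onto a finite simplicial complex, which records the latitudes dividing each component into bands of equal mass. It comes with an improved Moser--Trudinger inequality that treats all scales and all ranks at once (Proposition \ref{p:ineq}). The use of vanishing angular moments in this inequality is inspired by Bartolucci and Malchiodi \cite{BM}.

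$\bullet$ Test functions carried by disjoint meridians (Proposition \ref{p:test}). The meridians take the place of the disjoint curves of \cite{BJMR}.

$\bullet$ A computation of the homology of the relevant subcomplexes from the Bernstein--Gelfand--Gelfand resolution. Their Euler characteristic produces $c_n(k)$ (Proposition \ref{p:top}).

$\bullet$ A Borsuk--Ulam argument that removes the symmetry (Lemma \ref{l:BU} and Proposition \ref{p:link}). It adapts the classical use of $K$-theory Euler classes for cyclic groups of prime power order, see \cite{Mu,St,Cr}. See \cite{Bar} for the role of prime powers in such theorems.

\medskip

Section \ref{s:prelim} collects the compactness theorem, the dual form of the energy and some facts on root systems. Section \ref{s:proj} contains the projection and the improved inequality, and Section \ref{s:test} the test functions. Theorem \ref{t:crit} is proved in Section \ref{s:proof}. The Appendix evaluates $c_n(k)$ and derives Theorem \ref{t:main} and Corollary \ref{c:cases}.

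\medskip
\begin{center}{\bf Notation}\end{center}
\medskip

We identify $m\in\R^r$ with $\sum m_i\alpha_i$, where $\alpha_1,\dots,\alpha_r$ are the simple roots, and $m\le m'$ is meant coordinatewise. The symbols $(\cdot,\cdot)$ and $|\cdot|$ refer to an inner product on $\R^r$ invariant under the Weyl group $W$. We put $d_i=|\alpha_i|^2/2$, so that $a_{ij}=(\alpha_i,\alpha_j)/d_i$. Half the sum of the positive roots is $\delta$, and $(\delta,\alpha_i)=d_i$. The highest root has height $N-1$, and the maximum of $2(\delta,\alpha)/|\alpha|^2$ over all roots is also $N-1$. For these and other facts on root systems see \cite{Hu}.

We write $\theta=\rho/4\pi$. Constants $C,c>0$ may change from line to line, and may depend on $\g$, $k$, $n$ and the number $\e$ fixed in Section \ref{s:proj}.

\section{Preliminaries}\label{s:prelim}

The following compactness theorem is due to Lin, Yang and Zhong. For rank two see also \cite{JLW,BaM,LWYZ}.

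\begin{thm}[\cite{LYZ}]\label{t:compact}
Let $\g$ be of type $A_r$, $B_r$, $C_r$ or $G_2$, and let the $h_i$ be smooth and positive. As $\rho$ ranges over a compact subset of a box $\mathcal B_k$, the solutions of \eqref{toda} with zero average form a bounded set in $C^2(\Sigma)$.
\end{thm}

Its proof is by contradiction, from the fact that the local masses of a blow-up sequence are multiples of $4\pi$, and it allows $\rho$ to vary along the sequence. We use the theorem only to pass from almost every $\rho$ to every $\rho$. From now on $\Sigma$ is a sphere.

\subsection{The energy and its dual}

Let $X$ be the Hilbert space of $H^1$ maps $U:\Sigma\to\R^r$ modulo constants, and set $u_i=(U,\alpha_i)/d_i$. The solutions of \eqref{toda} are the critical points of
$$
I_\theta(U)=\frac1{8\pi}\int_\Sigma|\nabla U|^2\,dV_g-\sum_{i=1}^rd_i\theta_i\left(\log\int_\Sigma h_ie^{u_i}\,dV_g-\int_\Sigma u_i\,dV_g\right).
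$$
Multiplying the $h_i$ by constants, we may assume $h_i\ge1$. The brackets are then non-negative by Jensen's inequality, so $I_\theta(U)$ is non-increasing in each $\theta_i$.

By uniformization we may take $g$ conformal to the round metric of unit area, whose area element is denoted by $dV$. Let $J_\theta$ be the above functional for the round metric and $h_i\equiv1$. It is also non-increasing in each $\theta_i$, and it is invariant under rotations.

\begin{lem}\label{l:compare}
For each $\theta$ there are $U_0\in X$ and $C_0>0$ such that $|I_\theta(U+U_0)-J_\theta(U)|\le C_0$ for all $U\in X$.
\end{lem}

\begin{proof}
Let $\psi$ solve $-\Delta\psi\,dV=dV-dV_g$ in the round metric, and put $U_0=4\pi\psi\,\theta$. Then $\frac1{4\pi}\int(\nabla U,\nabla U_0)=\int(U,\theta)(dV-dV_g)$, and $(U,\theta)=\sum d_i\theta_iu_i$. Hence the quadratic and linear parts of $I_\theta(U+U_0)$ and $J_\theta(U)$ differ by a constant. The logarithmic terms differ by bounded amounts.
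\end{proof}

It is convenient to work with the free energy dual to $J_\theta$, as in \cite{CSW}. Let $\mathcal D$ be the set of $r$-tuples $f=(f_i)$ of positive probability densities in $L^2(dV)$, with the $L^2$ topology. Put
$$
\mathcal E_\theta(U,f)=\frac1{8\pi}\int|\nabla U|^2\,dV+\sum_id_i\theta_i\int\bigl(f_i\log f_i-(f_i-1)u_i\bigr)\,dV .
$$
This is convex in each variable. Its minimum over $f$ is $J_\theta(U)$, attained at $f_U=(e^{u_i}/\int e^{u_i}dV)_i$. Its minimum over $U$, which we call $F_\theta(f)$, is attained at the solution $U_{\theta,f}$ of $-\Delta U=4\pi\sum\theta_i(f_i-1)\alpha_i$. The maps $U\mapsto f_U$ and $(\theta,f)\mapsto U_{\theta,f}$ are continuous and commute with rotations. The definitions give
\begin{equation}\label{dual}
F_\theta(f_U)\le J_\theta(U),\qquad J_\theta(U_{\theta,f})\le F_\theta(f).
\end{equation}
By convexity of $\mathcal E_\theta(U_{\theta,f},\cdot)$ we also have
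\begin{equation}\label{segment}
F_\theta\bigl((1-s)f+s\,f_{U_{\theta,f}}\bigr)\le F_\theta(f),\qquad 0\le s\le1 .
\end{equation}
Set $\mu_i=\theta_if_i\,dV$. The Green function of the round sphere is $-\frac1{2\pi}\log|x-y|$ plus a constant, where $|x-y|$ is the chordal distance. Therefore
\begin{equation}\label{F}
F_\theta(f)=\sum_id_i\int\log f_i\,d\mu_i+\sum_{i,j}(\alpha_i,\alpha_j)\iint\log|x-y|\,d\mu_i\,d\mu_j+\text{const}.
\end{equation}

We use the stereographic coordinate $e^{t+\ii\phi}$, which identifies the sphere minus its poles with the flat cylinder $\R\times S^1$. Let $d(x,y)$ be the flat distance, and $\kappa(x,y)=\log^+(1/d(x,y))$. For a measure $\mu=\nu\,dt\,d\phi$ put
$$
\mathcal S(\mu)=\int\nu\log\nu\,dt\,d\phi-2\iint\kappa\,d\mu\,d\mu .
$$
Let $m(t)\in\R^r$ be the mass lying beyond the latitude $t$, that is
$$
m_i(t)=\mu_i(\{t'<t\})\quad\text{for }t<0,\qquad m_i(t)=\mu_i(\{t'>t\})\quad\text{for }t>0 .
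$$
Finally, define
$$
P(m)=2(\delta,m)-|m|^2=|\delta|^2-|m-\delta|^2 .
$$

\begin{lem}\label{l:cyl}
Uniformly for $f\in\mathcal D$ and $\theta$ in a compact subset of $(0,\infty)^r$,
$$
F_\theta(f)=\int_\R P(m(t))\,dt+\sum_id_i\,\mathcal S(\mu_i)+\sum_{i\ne j}|(\alpha_i,\alpha_j)|\iint\kappa\,d\mu_i\,d\mu_j+O(1).
$$
\end{lem}

\begin{proof}
The measure $dV$ is comparable to $e^{-2|t|}dt\,d\phi$. If $\nu_i$ is the density of $\mu_i$ on the cylinder, then $\log f_i=\log\nu_i+2|t|+O(1)$.

For $x=(t,\phi)$ and $y=(t',\phi')$, the formula for the chordal distance gives
$$
\log|x-y|=\max(t,t')-t^+-t'^++\log\bigl|1-e^{-|t-t'|+\ii(\phi-\phi')}\bigr|+O(1).
$$
The logarithm on the right equals $-\kappa(x,y)+O(1)$. The first three terms add up to $-t\wedge t'$, where $t\wedge t'$ is $\min(|t|,|t'|)$ if $tt'>0$ and is $0$ otherwise. By Fubini's theorem,
$$
\int|t|\,d\mu_i=\int_\R m_i\,dt,\qquad\iint t\wedge t'\,d\mu_i\,d\mu_j=\int_\R m_im_j\,dt .
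$$
Insert these in \eqref{F}, and use $(\alpha_i,\alpha_j)\le0$ for $i\ne j$.
\end{proof}

Thus the energy can be very negative for two reasons. The mass near a pole may stay for a long time in the region $\{P<0\}$, or some $\mathcal S(\mu_i)$ may be very negative.

\subsection{The sign of $P$}

For $n\ge N-1$ define
$$
Z=\sum_{\alpha\in\mathcal R'}[0,1]\,\alpha,\qquad\Omega_+=\N^r\setminus Z,\qquad
\Omega_-=\{\delta-w\delta+nm:\ w\in W,\ m\in\N^r\}\setminus\{0\}.
$$
Note that $\alpha_i\in\Omega_-$ for all $i$ and that $0\notin\Omega_\pm$. For $\tau>0$ we have
\begin{equation}\label{scale}
P(\tau m)=\tau^2P(m)+2(1-\tau)(\delta,\tau m).
\end{equation}

\begin{lem}\label{l:P}
The following hold.
\begin{itemize}
\item[(a)] $P\ge0$ on $Z+[0,1]^r=\sum_{\alpha>0}[0,1]\,\alpha$.
\item[(b)] $2(\delta,m)\le(N-1)|m|^2$ for all $m\in\Z^r$.
\item[(c)] $P\le0$ on $\Omega_-$, and $\Omega_-\subset\Omega_+$.
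\end{itemize}
\end{lem}

\begin{proof}
(a) If $m$ lies in this set, then $m-\delta\in\sum_{\alpha>0}[-\frac12,\frac12]\alpha$. For any $\xi\in\R^r$ there is $w\in W$ with
$$
(\xi,m-\delta)\le\tfrac12\sum_{\alpha>0}|(\xi,\alpha)|=(\xi,w\delta)\le|\xi|\,|\delta| .
$$
Take $\xi=m-\delta$.

(b) The reflections in the hyperplanes $2(\cdot,\alpha)/|\alpha|^2\in(N-1)\Z$ generate $W\ltimes(N-1)\Z^r$. The points $0$ and $\delta$ lie in one closed alcove of this group. Hence no point of the orbit of $0$ is closer to $\delta$ than $0$ is. The inequality $|\delta-(N-1)m|\ge|\delta|$ is (b).

(c) By (b) applied to $w^{-1}m$, we have $P(\delta-w\delta+nm)=n\bigl(2(w\delta,m)-n|m|^2\bigr)\le0$. It remains to show that $P>0$ on $Z\setminus\{0\}$. Let $j$ be in this set. Since $0<|j|^2=\sum j_i(j,\alpha_i)$, there is $i$ with $(j,\alpha_i)>0$. By (a), $0\le P(j+\alpha_i)=P(j)-2(j,\alpha_i)$.
\end{proof}

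\section{A projection onto a finite complex}\label{s:proj}

In Sections \ref{s:proj}--\ref{s:proof} we fix a prime power $n\ge N-1$, an index $k\ne0$ and a parameter $\theta$ with $4\pi\theta\in\mathcal B_k$. We choose $\e\in(0,1)$ so small that
$$
(1+\e)k_i<\theta_i\le\bar\theta_i:=(1-\e)(k_i+1)\qquad\text{for all }i .
$$
The group $G=\Z_n$ acts on the sphere by rotations in $\phi$, and hence on $X$ and $\mathcal D$. The subspace of invariant maps is $X^G$.

\subsection{Construction}

Consider the finite set
$$
\mathcal P=\{m\in\N^r:m\le k\}\times\{-,+\}
$$
with the product order, where $-<+$. Let $\Gamma$ be its order complex, whose simplices are the chains of $\mathcal P$. It is contractible, since $(0,-)$ is a least element. A point of $\Gamma$ can be read as a non-decreasing step function of $t$ going from $0$ to $k$. The vertices give its values, the signs give the hemisphere, and the barycentric coordinates give the lengths of the steps.

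The \emph{jumps} of a chain $(m^1,\cdot)<\dots<(m^s,\cdot)$ are the vectors
$$
m^1,\quad m^2-m^1,\quad\dots,\quad m^s-m^{s-1},\quad k-m^s .
$$
A jump is \emph{large} if one of its coordinates is at least $n$. Deleting a vertex merges two jumps. So the chains having a large jump form a subcomplex $\Gj$. Adding the vertex $(0,-)$ or $(k,+)$ to a chain only adds a zero jump.

The \emph{polar mass} of a vertex is $\sigma(m,-)=m$, $\sigma(m,+)=k-m$. Let $\Gamma_\pm$ be the subcomplex of chains all of whose vertices have polar mass in $\Omega_\pm$. We set
$$
Y_-=\Gj\cup\Gamma_-\ \subset\ Y_+=\Gj\cup\Gamma_+ .
$$
Since $k\ne0$, the set $Y_-$ is not empty.

Let $q=(q_{i,a})$, $1\le a\le k_i$, be an array of real numbers, non-decreasing in $a$. Put $\ell_i(t)=\#\{a:q_{i,a}<t\}$. For a vertex $v=(m,\pm)$ let
$$
\lambda_v(q)=\text{length of the interval }\{t:\ \pm t>0,\ \ell(t)=m\}.
$$
The vertices with $\lambda_v>0$ form a chain. The length is infinite for $v=(0,-)$ and $v=(k,+)$. For any other $v$ it is finite, and
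\begin{equation}\label{lip}
|\lambda_v(q)-\lambda_v(q')|\le2\max_{i,a}|q_{i,a}-q'_{i,a}| .
\end{equation}

Given $f\in\mathcal D$, define $q=q(f)$ by
$$
\int_{\{t<q_{i,a}\}}f_i\,dV=\frac a{k_i+1}.
$$
Because $f_i>0$, these numbers are unique and depend continuously on $f$. They divide the sphere into bands $A_{i,0},\dots,A_{i,k_i}$ of equal $f_i$-mass. Assign weights to the vertices as follows:
\begin{align*}
\pi_v&=(\lambda_v-1)^+&&\text{if }\sigma(v)\in\Omega_+,\\
\pi_v&=(1-\beta)^+\min\{1,(\lambda_v-1)^+\}&&\text{otherwise,}
\end{align*}
where $\beta$ is the sum of the weights of the first kind. The weights are finite and continuous in $f$. They do not all vanish, since either $\beta\ge1$ or $\pi_{(0,-)}>0$. Normalizing them, we obtain a continuous $G$-invariant map
$$
\Psi:\mathcal D\to\Gamma .
$$

\begin{lem}\label{l:Psi}
Suppose that $\Psi(f)\notin Y_+$. Then:
\begin{itemize}
\item[(a)] the sum of the $\lambda_v$ with $\sigma(v)\in\Omega_+$ is at most $1+\#\mathcal P$;
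\item[(b)] for each $i$, a strip $\{t_0\le t\le t_0+1\}$ meets at most $n$ of the bands $A_{i,a}$.
\end{itemize}
\end{lem}

\begin{proof}
If $\beta\ge1$, then $\Psi(f)\in\Gamma_+$. Hence $\beta<1$, which gives (a).

If (b) fails, then $q_{i,a+n-1}-q_{i,a}\le1$ for some $i$ and $a$. Every vertex with $a\le m_i\le a+n-2$ then has $\lambda_v\le1$, and so has weight zero. The chain supporting $\Psi(f)$ skips these $n-1$ consecutive values of the $i$-th coordinate. It therefore has a large jump, and $\Psi(f)\in\Gj$.
\end{proof}

We also record the angular moments of each band:
$$
\Theta(f)=\left(\int_{A_{i,a}}e^{\ii j\phi}f_i\,dV\right)_{1\le i\le r,\ 0\le a\le k_i,\ 1\le j\le n-1}\in\V .
$$
The map $\Theta$ is continuous and $G$-equivariant. Here $\V$ is the representation of $G$ containing each non-trivial character exactly $\mathsf k=\sum(k_i+1)$ times. In particular $\Theta(f)=0$ when $f$ is $G$-invariant.

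\subsection{An improved Moser--Trudinger inequality}

\begin{pro}\label{p:ineq}
There are $\eta>0$ and $L_0>0$ with the following property. If $f\in\mathcal D$ satisfies $\Psi(f)\notin Y_+$ and $|\Theta(f)|\le\eta$, then $F_{\bar\theta}(f)>-L_0$.
\end{pro}

\begin{proof}
Let $\mu_i=\bar\theta_if_i\,dV$, so that each band $A_{i,a}$ has $\mu_i$-mass $1-\e$.

\smallskip\noindent{\bf Step 1: the poles.}
For $t\ne0$ let $v(t)=(\ell(t),\operatorname{sign}t)$. Counting bands from the nearer pole gives
$$
m(t)\in(1-\e)\bigl(\sigma(v(t))+[0,1]^r\bigr).
$$
By Lemma \ref{l:Psi}(a), we have $\sigma(v(t))\in Z$ outside a set of bounded length. At such $t$, Lemma \ref{l:P}(a) and \eqref{scale} give $P(m(t))\ge2\e(\delta,m(t))$. Since $m$ is bounded,
\begin{equation}\label{long}
\int_\R P(m(t))\,dt\ge2\e\sum_id_i\int|t|\,d\mu_i-C .
\end{equation}

\smallskip\noindent{\bf Step 2: small discs have mass less than one.}
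The Fej\'er kernel $\mathcal F(\phi)=\sum_{|j|<n}(1-|j|/n)e^{\ii j\phi}$ is non-negative, and $\mathcal F(0)=n$. Choose $r_0\le\frac12$ such that $\mathcal F\ge n(1-\e/4)$ on $[-r_0,r_0]$. For every band and every $\phi_0$,
$$
\int_{A_{i,a}}\mathcal F(\phi-\phi_0)\,d\mu_i\le1-\e+C\eta .
$$
By Lemma \ref{l:Psi}(b), a disc of radius $r_0$ in the cylinder meets at most $n$ bands. Its $\mu_i$-mass is therefore at most $(1-\e+C\eta)/(1-\e/4)$. We fix $\eta$ so small that this is at most $\gamma:=1-\e/2$.

\smallskip\noindent{\bf Step 3: the terms $\mathcal S(\mu_i)$.}
We argue as in \cite{BrM}. Let $\chi(x)=\int\log^+(r_0/d(x,y))\,d\mu_i(y)$. By Step 2 and Jensen's inequality,
$$
e^{2\chi(x)}\le1+\frac1\gamma\int_{\{d(x,y)<r_0\}}\Bigl(\frac{r_0}{d(x,y)}\Bigr)^{2\gamma}d\mu_i(y).
$$
Since $\gamma<1$, the function $\psi=2\chi-2\e|t|$ satisfies $\int e^\psi\,dt\,d\phi\le C$. Integrate the inequality $\nu_i\log\nu_i\ge\nu_i\psi-e^{\psi-1}$, and use $\kappa\le\log^+(r_0/d)+\log(1/r_0)$. This yields
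\begin{equation}\label{short}
\mathcal S(\mu_i)\ge-2\e\int|t|\,d\mu_i-C .
\end{equation}

The terms with $i\ne j$ in Lemma \ref{l:cyl} are non-negative. So \eqref{long} and \eqref{short} give $F_{\bar\theta}(f)\ge-C$.
\end{proof}

Let $B_\V$ be the closed unit ball of $\V$. Define the $G$-equivariant map
$$
\Xi:X\to\Gamma\times B_\V,\qquad\Xi(U)=\left(\Psi(f_U),\ \frac{\Theta(f_U)}{\max\{\eta,|\Theta(f_U)|\}}\right).
$$
By \eqref{dual} and monotonicity, $F_{\bar\theta}(f_U)\le J_{\bar\theta}(U)\le J_\theta(U)$. This gives the following consequence.

\begin{cor}\label{c:Xi}
The map $\Xi$ sends $\{J_\theta\le-L_0\}$ into $(Y_+\times B_\V)\cup(\Gamma\times\partial B_\V)$. Moreover, if $f\in\mathcal D$ is $G$-invariant and $F_{\bar\theta}(f)\le-L_0$, then $\Psi(f)\in Y_+$.
\end{cor}

\section{Test functions}\label{s:test}

We now construct a map in the opposite direction, defined on the smaller complex $Y_-$.

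\begin{pro}\label{p:test}
For every $L\ge L_0$ there is a continuous map $\Phi:Y_-\to X^G$ such that $J_\theta\circ\Phi\le-L$, and such that the map $Y_-\to Y_+$ given by $y\mapsto\Psi(f_{\Phi(y)})$ is homotopic to the inclusion.
\end{pro}

\subsection{The densities}

Let $T$ be large, and let $y\in Y_-$ have barycentric coordinates $s_v$. For $1\le a\le k_i$ put
$$
p_{i,a}=-T\sum_{v=(m,-),\ m_i\ge a}s_v\ +\ T\sum_{v=(m,+),\ m_i<a}s_v .
$$
At most one of the two sums is non-zero. The array $p$ lists the jump times of the step function that takes the values of the chain in order, on intervals of lengths $Ts_v$, and passes from the sign $-$ to the sign $+$ at $t=0$. Thus
\begin{equation}\label{lengths}
\lambda_v(p)=Ts_v\qquad\text{for }v\ne(0,-),(k,+).
\end{equation}
If $y\in\Gj$, then for some $i$ at least $n$ of the numbers $p_{i,a}$ coincide.

Let $R_{i,a}$ be the $n$-th smallest of the distances $|p_{i,a}-p_{i,b}|$, $1\le b\le k_i$, where $b=a$ is included. If $k_i<n$, set $R_{i,a}=\infty$. Put
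$$
r_1=\frac1{2nr},\qquad\varrho_{i,a}=\min\bigl\{r_1,\ e^{-T^2}+R_{i,a}\bigr\}.
$$
Consider the disc in the cylinder with centre $(p_{i,a},2\pi i/(nr))$ and radius $\varrho_{i,a}$. Let $\omega_{i,a}$ be the uniform probability measure on the union of its $n$ images under $G$. Discs with different values of $i$ are at distance at least $r_1$ from each other.

For $\theta'$ on the segment $[\theta,\bar\theta]$ define $f^{y,\theta'}\in\mathcal D$ by
$$
\mu_i=\theta'_i\,f_i^{y,\theta'}dV=(1+\e)\sum_{a=1}^{k_i}\omega_{i,a}+\bigl(\theta_i'-(1+\e)k_i\bigr)\,dV .
$$
These densities are positive and $G$-invariant, and they depend continuously on $(y,\theta')$.

\begin{lem}\label{l:energy}
As $T\to\infty$, $F_{\theta'}(f^{y,\theta'})\to-\infty$ uniformly in $y\in Y_-$ and $\theta'\in[\theta,\bar\theta]$.
\end{lem}

\begin{proof}
We estimate the terms in Lemma \ref{l:cyl}, with constants independent of $T$. Those with $i\ne j$ are bounded, because the discs are separated and $dV$ has bounded density on the cylinder.

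The function $m(t)$ differs by a bounded amount in $L^1(\R)$ from the corresponding function for atoms of mass $1+\e$ at the latitudes $p_{i,a}$. By \eqref{lengths} and $P(0)=0$,
$$
\int_\R P(m(t))\,dt=T\sum_vs_v\,P\bigl((1+\e)\sigma(v)\bigr)+O(1).
$$
This is at most $CT$ for all $y$. For $y\in\Gamma_-$ it is at most $-cT+C$, by Lemma \ref{l:P}(c) and \eqref{scale}.

Now fix $i$ and drop it from the notation. By convexity,
$$
\int\nu\log\nu\,dt\,d\phi\le2(1+\e)\sum_a\log\frac1{\varrho_a}+C .
$$
Suppose that $\varrho_a<r_1$. There are at least $n$ indices $b$ with $|p_a-p_b|\le R_a\le\varrho_a$. For these $R_b\le2R_a$, so $\varrho_b\le2\varrho_a$. Each point in the support of $\omega_a$ is then within distance $4\varrho_a$ of all points of one disc of $\omega_b$, and this disc has mass $1/n$. Hence
$$
\sum_b\iint\kappa\,d\omega_a\,d\omega_b\ge\log\frac1{\varrho_a}-C .
$$
The same bound is trivial when $\varrho_a=r_1$. It follows that
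$$
\mathcal S(\mu)\le\bigl(2(1+\e)-2(1+\e)^2\bigr)\sum_a\log\frac1{\varrho_a}+C\le-2\e\sum_a\log\frac1{\varrho_a}+C .
$$
So $\mathcal S(\mu_i)\le C$ for all $i$. If $y\in\Gj$, some radius equals $e^{-T^2}$, and then $\mathcal S(\mu_i)\le-2\e T^2+C$ for that $i$.

The energy is therefore at most $-cT+C$ on $\Gamma_-$, and at most $CT-cT^2$ on $\Gj$.
\end{proof}

\subsection{Composition with the projection}

\begin{lem}\label{l:homotopy}
For large $T$, the points $y$ and $\Psi(f^{y,\bar\theta})$ lie in a common simplex of $Y_+$, for every $y\in Y_-$.
\end{lem}

\begin{proof}
Let $q=q(f^{y,\bar\theta})$. The $\mu_i$-mass below $q_{i,a}$ is $(1-\e)a$, and the mass above it is $(1-\e)(k_i+1-a)$. On the other hand,
$$
\mu_i(\{t<p_{i,a}+r_1\})\ge(1+\e)a,\qquad\mu_i(\{t>p_{i,a}-r_1\})\ge(1+\e)(k_i+1-a).
$$
Hence $|q_{i,a}-p_{i,a}|\le r_1$. By \eqref{lip} and \eqref{lengths}, we get $|\lambda_v(q)-Ts_v|\le1$ for $v\ne(0,-),(k,+)$. So the chain supporting $\Psi(f^{y,\bar\theta})$ is contained in the chain supporting $y$, enlarged by $(0,-)$ and $(k,+)$.

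If $y\in\Gj$, the enlarged chain is a simplex of $\Gj$. If $y\in\Gamma_-\subset\Gamma_+$, then $\beta\ge T-2\,\#\mathcal P\ge1$. The two added vertices then have weight zero, and both points lie in the simplex of $y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:test}]
Choose $T$ so that Lemma \ref{l:homotopy} holds and $F_{\theta'}(f^{y,\theta'})\le-L$ for all $y$ and $\theta'$. Put $U'=U_{\theta',f^{y,\theta'}}\in X^G$, and let $\Phi(y)$ be its value at $\theta'=\theta$. By \eqref{dual} and monotonicity,
$$
F_{\bar\theta}(f_{U'})\le J_{\bar\theta}(U')\le J_{\theta'}(U')\le-L .
$$
In particular $J_\theta\circ\Phi\le-L$.

The homotopy has three stages. First move $\theta'$ from $\theta$ to $\bar\theta$, which deforms $f_{\Phi(y)}$ through the densities $f_{U'}$. Next, at $\theta'=\bar\theta$, join $f_{U'}$ to $f^{y,\bar\theta}$ by the segment in \eqref{segment}. Throughout these two stages the densities are $G$-invariant and satisfy $F_{\bar\theta}\le-L_0$. Their images under $\Psi$ stay in $Y_+$, by Corollary \ref{c:Xi}. Finally, join $\Psi(f^{y,\bar\theta})$ to $y$ by a segment, using Lemma \ref{l:homotopy}.
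\end{proof}

\section{Proof of Theorem \ref{t:crit}}\label{s:proof}

We first compute the homology of $Y_\pm$. We then prove a Borsuk--Ulam lemma and use it to set up the min-max scheme.

\subsection{On the topology of $Y_-$ and $Y_+$}

\begin{pro}\label{p:top}
The inclusion induces an isomorphism $\widetilde H_*(Y_-;\C)\to\widetilde H_*(Y_+;\C)$, and $1-\chi(Y_-)=c_n(k)$.
\end{pro}

We translate this into commutative algebra. The link between order complexes and resolutions over semigroup rings goes back to \cite{LS}. Let
$$
\sS=\C[x_1,\dots,x_r],\qquad\sR=\sS/(x_1^n,\dots,x_r^n),
$$
both graded by $\N^r$. We call this grading the \emph{weight}, and write $M(m)$ for the part of weight $m$ of a graded object $M$. All complexes below vanish in negative homological degrees and are finite-dimensional in each weight. The \emph{character} of such a complex is the series $\operatorname{ch}M=\sum_m\chi(M(m))\,x^m$.

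For $\Omega=\Omega_\pm$, let $M_\pm$ be the free $\sR$-module on the symbols $[m^1<\dots<m^s]$, $s\ge0$, where each $m^a\in\Omega$ and none of the differences $m^a-m^{a-1}$ is large. Here $m^0=0$. Such a symbol has homological degree $s$ and weight $m^s$. Put
$$
\partial[m^1<\dots<m^s]=\sum_{a=1}^{s-1}(-1)^{a-1}[\cdots\widehat{m^a}\cdots]+(-1)^{s-1}x^{m^s-m^{s-1}}[m^1<\dots<m^{s-1}],
$$
where a symbol with a large difference is read as zero.

Thus $M_\pm(m)$ is the augmented chain complex of the poset $\{m'\in\Omega:m'\le m\}$, modulo the chains having a large jump on the way from $0$ to $m$. If $m\in\Omega$, appending $m$ to a chain only adds a zero jump, and this gives a contracting homotopy. Hence
\begin{equation}\label{acyclic}
M_\pm(m)\ \text{is acyclic for every }m\in\Omega_\pm .
\end{equation}

\begin{lem}\label{l:tensor}
There are isomorphisms $\widetilde H_{s-1}(Y_\pm;\C)\cong H_s\bigl((M_\pm\otimes_\sR M_\pm)(k)\bigr)$, compatible with the inclusions.
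\end{lem}

\begin{proof}
A basis of $(M_\pm\otimes_\sR M_\pm)(k)$ consists of the elements
$$
x^j\,[m^1<\dots<m^s]\otimes[\tilde m^1<\dots<\tilde m^u],
$$
where $m^s+j+\tilde m^u=k$ and $j$ is not large. Associate with such an element the oriented simplex with vertices
$$
(m^1,-),\dots,(m^s,-),\ (k-\tilde m^1,+),\dots,(k-\tilde m^u,+).
$$
We obtain exactly the chains of $\Gamma_\pm$ without large jumps. This includes the empty chain when $k$ is not large. The differential corresponds to the simplicial boundary.

If $k$ is not large, $\Gj$ is empty and we have the augmented chain complex of $Y_\pm$. If $k$ is large, we have the chain complex of the pair $(Y_\pm,\Gj)$, and $\Gj$ is a cone with apex $(0,-)$.
\end{proof}

\begin{lem}\label{l:nak}
Let $\mathsf B$ be $\sS$ or $\sR$, let $M$ be a complex of graded $\mathsf B$-modules, and let $\Omega\subset\N^r$. Suppose that $H_*(M)$ vanishes in all weights in $\Omega$, and that $\Tor_*^{\mathsf B}(M,\C)$ vanishes in all weights outside $\Omega$. Then $M$ is acyclic.
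\end{lem}

\begin{proof}
Otherwise let $m$ be a minimal weight of $H_*(M)$, so that $m\notin\Omega$. Tensor $M$ with the minimal free resolution of $\C$, in which every generator but the first has non-zero weight. In weight $m$, the result has a finite filtration whose quotients are $M(m)$ and shifted copies of $M(m')$ with $m'<m$. The latter are acyclic. So $\Tor_*^{\mathsf B}(M,\C)(m)=H_*(M)(m)\neq0$, a contradiction.
\end{proof}

\begin{lem}\label{l:bgg}
There is a complex $\mathcal C$ of free graded $\sS$-modules with one generator $e_w$ for each $w\in W$. The weight of $e_w$ is $\delta-w\delta$, and its homological degree is the length of $w$. The homology of $\mathcal C$ has all its weights in $Z$, and $\operatorname{ch}\mathcal C=\prod_{\alpha\in\mathcal R'}(1-x^\alpha)$.
\end{lem}

\begin{proof}
Let $\mathfrak n\subset\g$ be spanned by the negative root spaces, graded so that the root $-\alpha$ has weight $\alpha$. The theorem of Bernstein, Gelfand and Gelfand \cite{BGG} resolves the trivial module by Verma modules. This is a graded free resolution of $\C$ over the enveloping algebra $\mathcal U(\mathfrak n)$, with one generator for each $w$, of the stated weight and degree.

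Let $\mathfrak n'=[\mathfrak n,\mathfrak n]$. Its weights are the elements of $\mathcal R'$, and $\C\otimes_{\mathcal U(\mathfrak n')}\mathcal U(\mathfrak n)=\sS$. Let $\mathcal C$ be the result of applying $\C\otimes_{\mathcal U(\mathfrak n')}$ to the resolution. By the Poincar\'e--Birkhoff--Witt theorem the resolution is also free over $\mathcal U(\mathfrak n')$, so $H_*(\mathcal C)=H_*(\mathfrak n';\C)$. This is also the homology of the Chevalley--Eilenberg complex $\Lambda^*\mathfrak n'$. The weights of that complex are sums of distinct elements of $\mathcal R'$, and its character is the stated product.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:top}]
We define an $\sS$-linear chain map $\mathcal C\to M_-$ by induction on the length. Send $e_1$ to the empty symbol. For $w\ne1$, the image of $\partial e_w$ is a cycle of weight $\delta-w\delta\in\Omega_-$. By \eqref{acyclic} it is a boundary, and we send $e_w$ to a primitive.

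We check the hypotheses of Lemma \ref{l:nak} for the mapping cone, with $\mathsf B=\sS$ and $\Omega=\Omega_-$. The cone is acyclic in the weights of $\Omega_-$, by \eqref{acyclic}, Lemma \ref{l:bgg} and $\Omega_-\cap Z=\emptyset$. The weights of $\Tor^\sS_*(\mathcal C,\C)$ lie in $\Omega_-\cup\{0\}$. By the Koszul resolution, those of $\Tor_*^\sS(\sR,\C)$ lie in $\{0,n\}^r$. The generators of $M_-$ have weights in $\Omega_-\cup\{0\}$, and this set is stable under adding elements of $n\N^r$. So the weights of $\Tor_*^\sS(M_-,\C)$ lie in $\Omega_-\cup\{0\}$ as well. In weight zero the map $\mathcal C\to M_-$ is an isomorphism. The lemma now shows that $\mathcal C\to M_-$ is a quasi-isomorphism.

In particular $M_-$ is acyclic in all weights of $\Omega_+=\N^r\setminus Z$. By \eqref{acyclic}, the same holds for $M_+/M_-$. This quotient is free over $\sR$ on generators with weights in $\Omega_+$. By Lemma \ref{l:nak} with $\mathsf B=\sR$, it is acyclic. So $M_-\to M_+$ is a quasi-isomorphism of free complexes, and therefore so is its tensor square. With Lemma \ref{l:tensor}, this proves the first assertion.

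Finally, since $M_-$ is free over $\sR$,
$$
\operatorname{ch}(M_-\otimes_\sR M_-)=\frac{(\operatorname{ch}M_-)^2}{\operatorname{ch}\sR}=\prod_{\alpha\in\mathcal R'}(1-x^\alpha)^2\ \prod_{i=1}^r\frac{1-x_i}{1-x_i^n}.
$$
By Lemma \ref{l:tensor}, the coefficient of $x^k$ on the left is $1-\chi(Y_-)$.
\end{proof}

\subsection{A Borsuk--Ulam lemma}

Let $\zeta=e^{2\pi\ii/n}$. Let $B_l$ be the closed unit ball of $\C^l$, on which the generator of $G$ acts as multiplication by $\zeta$. The action on $\Gamma$ is trivial. As usual, $(\Gamma,Y)\times(B,\partial B)$ denotes the pair $(\Gamma\times B,\ Y\times B\cup\Gamma\times\partial B)$.

\begin{lem}\label{l:BU}
Suppose that $c_n(k)\ne0$. For large $l$, there is no $G$-equivariant map of pairs
$$
(\Gamma,Y_-)\times(B_l,\partial B_l)\longrightarrow(\Gamma,Y_+)\times(B_\V,\partial B_\V)
$$
whose restriction $Y_-\times\{0\}\to Y_+\times\{0\}$ is homotopic to the inclusion.
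\end{lem}

\begin{proof}
We use two standard facts on equivariant complex $K$-theory, see \cite{Se}. Let $R(G)=\Z[z]/(z^n-1)$ be the representation ring. First, $K_G^*(\Gamma,Y)=K^*(\Gamma,Y)\otimes R(G)$, because the action is trivial. Second, let $B$ be the ball of a complex representation with characters $z^{j_1},z^{j_2},\dots$. Multiplication by the Thom class is an isomorphism of $K_G^*(\Gamma,Y)$ onto $K_G^*((\Gamma,Y)\times(B,\partial B))$, and the Thom class restricts at the origin to $\prod_a(1-z^{j_a})$.

Since $\Gamma$ is contractible, $K^*(\Gamma,Y_\pm)=\widetilde K^{*-1}(Y_\pm)$. Let $\iota$ be the inclusion $Y_-\subset Y_+$. By Proposition \ref{p:top} and the Chern character, there is $\xi\in K^*(\Gamma,Y_+)$ such that $\iota^*\xi$ has infinite order. Choose a homomorphism $\Lambda:K^*(\Gamma,Y_-)\to\Z$ with $\Lambda(\iota^*\xi)=D_0\ne0$. These choices do not depend on $l$.

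Suppose that the map exists. Pull back the product of $\xi$ with the Thom class of $\V$. The result is the product of some $\xi'\in K_G^*(\Gamma,Y_-)$ with the Thom class of $\C^l$. The map sends the fixed set $\Gamma\times\{0\}$ into $\Gamma\times\{0\}$, and restricting to it gives
$$
\iota^*\xi\otimes\prod_{j=1}^{n-1}(1-z^j)^{\mathsf k}=\xi'\cdot(1-z)^l .
$$
Apply $\Lambda$ and set $z=\zeta$. Since $\prod_{j=1}^{n-1}(1-\zeta^j)=n$, we find that $(1-\zeta)^l$ divides $D_0\,n^{\mathsf k}$ in $\Z[\zeta]$. But $n$ is a power of a prime $p$, so $1-\zeta$ has norm $p$. Taking norms gives a contradiction for large $l$.
\end{proof}

\subsection{Min-max scheme}

We return to the functional $I_\theta$, which has no symmetry.

\begin{pro}\label{p:link}
Suppose that $c_n(k)\ne0$. Then there are $j\ge0$, a level $L_1\in\R$ and a continuous map $\varphi:S^j\to\{I_\theta\le L_1\}$ that is not null-homotopic in $\{I_\theta\le L_1+2\}$.
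\end{pro}

\begin{proof}
Suppose not, and put $C_1=2C_0+2$. By Lemma \ref{l:compare}, for every level $c$ and every $j\ge0$,
\begin{equation}\label{fill}
\text{every map }S^j\to\{J_\theta\le c\}\text{ extends to the ball with values in }\{J_\theta\le c+C_1\}.
\end{equation}

Fix $l$ as in Lemma \ref{l:BU}. Give $\Gamma\times B_l$ a finite $G$-equivariant cell structure in which $\Gamma\times\{0\}$ and
$$
\mathcal A=(Y_-\times B_l)\cup(\Gamma\times\partial B_l)
$$
are subcomplexes. The group permutes freely the cells outside $\Gamma\times\{0\}$. Let $d=\dim(\Gamma\times B_l)$. Let $\Phi:Y_-\times\{0\}\to X^G$ be given by Proposition \ref{p:test} with $L=L_0+dC_1$.

We extend $\Phi$ equivariantly to $\mathcal A$, one dimension at a time. Send all the remaining vertices to a single point in the image of $\Phi$. Suppose that the extension is defined on the $j$-skeleton, with $J_\theta\le-L+jC_1$. Choose one cell from each orbit of the remaining $(j+1)$-cells, and extend over it by \eqref{fill}. Then extend over the rest of the orbit by equivariance. Since $J_\theta$ is $G$-invariant, the bound $J_\theta\le-L+(j+1)C_1$ holds on all these cells. After $d$ steps we have an equivariant map $\mathcal A\to\{J_\theta\le-L_0\}$.

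The spaces $X^G$ and $X$ are linear. We can therefore extend this map first over $\Gamma\times\{0\}$, with values in $X^G$, and then equivariantly over the other cells of $\Gamma\times B_l$. Now compose with $\Xi$. By Corollary \ref{c:Xi} and Proposition \ref{p:test}, the composition is a map of the kind excluded by Lemma \ref{l:BU}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:crit}]
Fix $\theta$ with $4\pi\theta\in\mathcal B_k$, and take $\varphi$ and $L_1$ from Proposition \ref{p:link}. For $s\le1$ define
$$
\mathfrak m(s)=\inf_{\tilde\varphi}\ \max\ I_{s\theta}\circ\tilde\varphi,
$$
where $\tilde\varphi$ ranges over the continuous extensions of $\varphi$ to the ball. The function $\mathfrak m$ is finite and non-increasing, and $\mathfrak m(s)\ge\mathfrak m(1)\ge L_1+2$. By compactness of $S^j$, there is $s_0<1$ such that $I_{s\theta}\circ\varphi\le L_1+1$ for $s\in(s_0,1)$.

Struwe's monotonicity argument \cite{Str,DJLW,Je} shows that $\mathfrak m(s)$ is a critical value of $I_{s\theta}$ at every $s\in(s_0,1)$ where $\mathfrak m$ is differentiable. We recall the proof. Write
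$$
I_{s\theta}(U)=\frac1{8\pi}\|\nabla U\|_2^2-sH(U),\qquad H\ge0 .
$$
For small $\tau>0$ choose $\tilde\varphi$ with $I_{(s-\tau)\theta}\circ\tilde\varphi\le\mathfrak m(s-\tau)+\tau$. Then $\max I_{s\theta}\circ\tilde\varphi\to\mathfrak m(s)$ as $\tau\to0$. At the points of its image where $I_{s\theta}\ge\mathfrak m(s)-\tau$, we have
$$
H=\frac{I_{(s-\tau)\theta}-I_{s\theta}}\tau\le\frac{\mathfrak m(s-\tau)-\mathfrak m(s)}\tau+2 .
$$
These points therefore stay in a fixed ball of $X$. If there were no Palais--Smale sequence at level $\mathfrak m(s)$ in a larger ball, the deformation lemma would push $\tilde\varphi$ below $\mathfrak m(s)$ without moving $\varphi$. So there is a bounded Palais--Smale sequence at this level. It has a convergent subsequence, because $H'$ is compact by the Moser--Trudinger inequality.

Thus \eqref{toda} is solvable with parameter $s\rho$ for almost every $s\in(s_0,1)$. In types $A_r$, $B_r$, $C_r$ and $G_2$, let $s\to1$ along such values. By Theorem \ref{t:compact}, a subsequence of the solutions converges to a solution with parameter $\rho$.

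For general $\g$, the set of solvable parameters is a Borel set. Indeed, the parameters admitting a solution with $\|\nabla U\|_2\le R$ form a closed set for each $R$. On each ray from the origin, we have shown that the unsolvable parameters in $\mathcal B_k$ have left density zero at every point of $\mathcal B_k$. By the Lebesgue density theorem they form a null subset of the ray. Fubini's theorem completes the proof.
\end{proof}

\section{Appendix: the numbers $c_n(k)$}

Put
$$
D(x)=\prod_{\alpha>0}(1-x^\alpha),\qquad E(x)=\frac{D(x)^2}{\prod_i(1-x_i)}=\sum_jE_j\,x^j .
$$
The polynomial $E$ has degree $2b_i-1$ in $x_i$. By \eqref{cn},
\begin{equation}\label{sum}
c_n(k)=\sum\bigl\{E_j:\ j\le k,\ \ j\equiv k\ (\mathrm{mod}\ n\Z^r)\bigr\}.
\end{equation}

\begin{lem}\label{l:cong}
Let $N$ be a power of a prime $p$, and let $k_i\ge2b_i-N$ for all $i$. Then $c_N(k)\equiv\pm1\pmod p$.
\end{lem}

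\begin{proof}
If $E_j\ne0$, then $j_i<k_i+N$. So the condition $j\le k$ in \eqref{sum} follows from the congruence. Let $\mathcal T$ be the group of homomorphisms $y:\Z^r\to\C^*$ with $y^N=1$, written $m\mapsto y^m$. Then
$$
c_N(k)=N^{-r}\sum_{y\in\mathcal T}y^{-k}E(y).
$$
Only the \emph{regular} elements contribute, namely those with $y^\alpha\ne1$ for all roots $\alpha$.

The regular elements form a single $W$-orbit, an observation going back to Kostant \cite{Ko}. To see this, write $y^m=e^{2\pi\ii(\xi,m)}$. Using $W$ and translations by coroots, we may place $\xi$ in the open fundamental alcove. The numbers $N(\xi,\alpha_i)$ are then positive integers, and $(\xi,\alpha)<1$ for the highest root $\alpha$. That root has height $N-1$, so all these integers equal $1$. The orbit is thus that of the element $y_0$ with $y_0^{\alpha_i}=\zeta=e^{2\pi\ii/N}$ for all $i$.

Weyl's denominator formula reads $D=\sum_w\operatorname{sgn}(w)\,x^{\delta-w\delta}$. The exponents are distinct modulo $N\Z^r$, because $\delta$ lies in an open alcove of $W\ltimes N\Z^r$. By Parseval's identity, $N^{-r}\sum_{y\in\mathcal T}|D(y)|^2=|W|$. Since $|D|^2$ is $W$-invariant, it follows that $N^{-r}|D(y)|^2=|W|/|Wy_0|$ for regular $y$. Moreover $D(y)^2=\pm y^{2\delta}|D(y)|^2$, with a sign independent of $y$.

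Choose a strictly dominant $\lambda\in\Z^r$ congruent to $k-2\delta$ modulo $N\Z^r$. The preceding identities give
$$
c_N(k)=\pm\sum_{w\in W}\frac{y_0^{-w\lambda}}{\prod_i\bigl(1-y_0^{\,w\alpha_i}\bigr)} .
$$

Let $\Pi$ be the convex hull of $W\lambda$. Its tangent cone at the vertex $w\lambda$ is generated by the lattice basis $-w\alpha_1,\dots,-w\alpha_r$. By Brion's theorem \cite{Br}, the generating function of the lattice points of a lattice polytope is the sum of those of its vertex cones. Here this reads
$$
\sum_{m\in\Pi\cap\Z^r}x^m=\sum_{w\in W}\frac{x^{w\lambda}}{\prod_i(1-x^{-w\alpha_i})} .
$$
Evaluating at $x=y_0^{-1}$, we obtain
$$
c_N(k)=\pm\sum_{m\in\Pi\cap\Z^r}y_0^{-m}\ \equiv\ \pm\,\#(\Pi\cap\Z^r)\pmod{(1-\zeta)\Z[\zeta]}.
$$
Both ends are integers, so the congruence holds modulo $p$.

A Coxeter element of $W$ has order $N$ and fixes no non-zero vector. It generates a $p$-group acting on $\Pi\cap\Z^r$, with the origin as its only fixed point. Hence $\#(\Pi\cap\Z^r)\equiv1\pmod p$.
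\end{proof}

\begin{lem}\label{l:div}
If $n\ge2N-1$ and $k\in n\N^r$, then $c_n(k)=1$.
\end{lem}

\begin{proof}
If $E_j\ne0$, then $j/2\in\sum_{\alpha>0}[0,1]\alpha$. By Lemma \ref{l:P}(a), $|j|^2\le4(\delta,j)$. Suppose that $j=nm$ with $m\in\Z^r\setminus\{0\}$. Lemma \ref{l:P}(b) then gives
$$
n|m|^2\le4(\delta,m)\le2(N-1)|m|^2,
$$
which is false. So only $E_0=1$ contributes to \eqref{sum}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cases} and Theorem \ref{t:main}]
Cases (i) and (ii) follow from Theorem \ref{t:crit}, using Lemmas \ref{l:cong} and \ref{l:div} respectively. Theorem \ref{t:main} is case (i) for $SU(N)$. For equal parameters we have $k=(k_1,\dots,k_1)$. If $k_1>\operatorname{lcm}(1,2,\dots,2N-2)$, then $k_1$ is divisible by a prime power $n\ge2N-1$, and case (ii) applies.
\end{proof}

\end{document}
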